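# On Smale's 17th problem over the reals with a planted solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider square systems of random real quadratic equations whose right-hand side is generated by an unknown point and, more generally, the recovery of a matrix of fixed rank from Gaussian linear measurements. Let $k$ be the number of degrees of freedom. We describe a polynomial time algorithm which, given exactly $k$ equations, returns with high probability a list containing the planted solution. Given $k+1$ equations, it returns that solution alone. With fewer than $k$ equations the solution is not even isolated. The algorithm is a real homotopy method. The main step is to prove that its path has no folds, although the Jacobian is square and nearly singular.

## 1. Introduction and main result

Smale's 17th problem [Sma98] asks for a polynomial time algorithm that finds a zero of a random square polynomial system. Over $\mathbb C$ it was solved by following a root along a homotopy [BP09, BC11, Lai17]. Over $\mathbb R$, roots collide and disappear along such paths. Montanari and Subag [MS24] used Hessian descent instead. For moderate degrees they solve Gaussian systems of $d-O(\sqrt{d\log d})$ equations in $d$ variables, the slack serving to keep the Jacobian away from a square matrix.

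We study the version of the problem in which the equations are measurements of an unknown point, and that particular point must be found. Our aim is to do so with no slack. We treat two cases together.

- *Rectangular case.* Here $\mathbb V=\mathbb R^{d_1\times d_2}$, $d=d_1+d_2$, and $\mathcal X\subset \mathbb V$ is the manifold of matrices of rank $r$. Its dimension is $k=r(d-r)$.
- *Symmetric case.* Here $\mathbb V$ is the space of symmetric $d\times d$ matrices, and $\mathcal X$ consists of the positive semidefinite ones of rank $r$. Its dimension is $k=rd-\binom r2$. In scalar formulas we put $d_1=d_2=d/2$.

We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for operator norms, and $s_1\ge s_2\ge\cdots$ for singular values. Let $A_1,\dots,A_n$ be independent standard Gaussian vectors of $\mathbb V$, and put $\mathcal AX=(\langle A_i,X\rangle)_{i\le n}$. The input is $\mathcal A$ and $y=\mathcal AX_*$, where $X_*\in\mathcal X$ is deterministic and unknown.

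We fix $r$ and $\kappa$, and assume $d_1,d_2\ge d/\kappa$. Constants $c,C$ depend only on $r,\kappa$ and on constants chosen earlier. "With high probability" (w.h.p.) refers to $d\to\infty$, uniformly in $X_*$. As in [MS24], we count operations on real numbers, including square roots. The algorithm may also draw Gaussian and uniform variables.

**Theorem 1.** *Suppose the nonzero singular values of $X_*$ lie in $[e^{-d^{1/10}},e^{d^{1/10}}]$. There is an algorithm with running time at most $d^C$ such that, w.h.p.:*

1. *If $n=k$, it returns a list of matrices, one of which is an approximate solution with limit $X_*$.*
2. *If $n=k+1$, it returns a single matrix, which is an approximate solution with limit $X_*$.*

Approximate solutions are defined in Section 1.1. The count in part 1 is optimal. If $n<k$, then $\mathcal A$ almost surely maps the tangent space at $X_*$ onto $\mathbb R^n$, so the solutions near $X_*$ form a manifold of positive dimension. The count in part 2 is the one at which Eldar, Needell and Plan [ENP12] proved uniqueness, which they proposed as a benchmark for tractable methods.

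In the symmetric case with $r=1$, the forms $F_i(x)=\langle A_i,xx^\top\rangle$ are exactly the random quadrics of [MS24]. Thus, for a unit vector $x_*\in\mathbb R^d$, we solve the square real system $F_i(x)=F_i(x_*)$, $i\le d$, in polynomial time. One more equation lets us return $\pm x_*$.

The rank is fixed throughout, and the exponent $C$ is not optimized. We do not address the homogeneous problem with no planted solution.

Theorem 1 is proved in Section 8 by combining the next two results with a multi-scale search. Both assume the normalization $1\le s_r(X_*)<2$.

**Theorem 2 (Warm start).** *Let $n=k$, $s_1(X_*)\le 2e^{2d^{1/10}}$, and fix $\delta\in(0,1/4)$. Algorithm 1 runs in polynomial time and w.h.p. returns $\hat X_0\in\mathcal X$ with $|\hat X_0-X_*|\le\delta$.*

**Theorem 3 (Real homotopy).** *There are constants $\delta,c_0,C_1,C$ with the following property. Put $M=\lceil C_1\log d\rceil$ and $\varsigma=c_0M/\sqrt d$, and let $e^0\in\mathbb R^n$ be deterministic with $\varsigma\le|e^0|\le2\varsigma$. W.h.p., for every starting point $\hat X_0\in\mathcal X$ within $\delta$ of $X_*$, Algorithm 2 runs in polynomial time and does the following.*

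1. *If $n=k$, then on the data $\mathcal AX_*+e^0$ it returns $X$ with $|X-X_*|\le C\sqrt{M/d}$.*
2. *Let $n=k+M$. Let $e^0,e^1,\dots$ be the vertices of a deterministic polygonal path with at most $d$ edges, along which $d^{-3}\le|e|\le2\varsigma$. On the successive data $\mathcal AX_*+e^i$ it returns matrices $X^i$ with*
$$|X^i-X_*|\le C|e^i|/\sqrt M,\qquad |\mathcal A(X^i-X_*)-e^i|\le C|e^i|\sqrt{M/d}.$$

### 1.1 Approximate solutions

Near each $X\in\mathcal X$, the manifold is the graph of a rational map over the tangent space $T_X$; see (2.1). A Newton step solves the first $k$ equations of $\mathcal A(X+\xi)=y$ for $\xi\in T_X$, and moves to the point of $\mathcal X$ above $X+\xi$. Following Smale, we call $X^0$ an *approximate solution with limit $X_*$* if its Newton iterates satisfy $|X^i-X_*|\le2^{1-2^i}|X^0-X_*|$ for all $i$.

### 1.2 Optimization

For data $y'$ and a center $X^\circ$, define on $\mathcal X$ the energy
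$$H(X)=\tfrac12|\mathcal AX-y'|^2+\lambda\phi(X)+\tfrac\Lambda2|X-X^\circ|^2,\qquad \phi(X)=\sum_{i\le r}\log s_i(X).\tag{1.1}$$

When $n=k$, the smallest eigenvalues of the Gauss–Newton matrix are of order $i^2/d$, $i=1,2,\dots$. A penalty $\lambda\asymp\mu^2/d$ therefore dominates about $\mu$ of them. We will show that $H$ then has a critical point at distance of order $\sqrt{\mu/d}$ from $X_*$.

At that point the residual contributes an indefinite term to the Hessian. This term has the same order as the penalty at every scale $\mu$, so positivity depends on exact constants. We prove that it holds for all $\mu$ between $C\log d$ and $cd$.

### 1.3 Warm start

The map $\mathrm{Sh}$ below is a singular value shrinker, defined before Lemma A.4.

> **Algorithm 1.** Set aside $\lceil d^{1/8}\rceil$ blocks of $\lceil\sqrt d\rceil$ equations, and let $\mathcal A,y$ denote the remaining ones. Put $E_0=\{0\}\subset\mathbb V$. For $t=0,1,\dots$:
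>
> 1. Fit $P_t\in E_t$ to block $t$ by least squares, and let $\hat u_t$ be the mean squared residual. If $\hat u_t\le\delta^2/10$, return the rank $r$ truncation of $P_t$.
> 2. Let $v_t$ be the component of $y-\mathcal AP_t$ orthogonal to $v_0,\dots,v_{t-1}$. Put $\alpha_t=|v_t|/\hat u_t$ and $Y_t=P_t+(\alpha_t|v_t|)^{-1}\Pi_{E_t^\perp}\mathcal A^*v_t$.
> 3. Put $\tau_t^{-2}=\sum_{i\le t}\alpha_i^2$ and $\bar Y_t=\tau_t^2\sum_{i\le t}\alpha_i^2Y_i$. Round $\tau_t\sqrt d$ to a power $s$ of $1+1/d$, and put $E_{t+1}=E_t+\mathbb R\,\mathrm{Sh}(\bar Y_t/s)$.

### 1.4 Real homotopy

To *follow* a path of parameters means to traverse it in steps of size $d^{-C_3}$, performing $\lceil\log d\rceil$ Newton steps for $\nabla H=0$ after each. The constants $C_3$ and $\epsilon_0$ are chosen in Section 7.

> **Algorithm 2.** Put $X^\circ=\hat X_0$ and $\Lambda_0=\epsilon_0^2n$, and start at $\hat X_0$.
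>
> 1. Follow $(\lambda,\Lambda)$ along the segments $(0,\Lambda_0)\to(\Lambda_0,\Lambda_0)\to(\Lambda_0,0)$.
> 2. Follow $\lambda$ down to $4M^2/d$ if $n=k$, and down to $0$ if $n=k+M$.
> 3. Whenever new data arrive, follow the segment from the old data to the new, with $\lambda=\Lambda=0$.

### 1.5 Multi-scale search

Algorithm 2 needs $M$ spare equations to reach high accuracy. We draw these equations ourselves and search for their right-hand sides. A guess that is wrong by much more than its mesh rarely produces a small residual, so only polynomially many guesses survive at each scale. Below, $\mathbf e_1$ is the first coordinate vector and $C_2$ is a large constant.

> **Algorithm 3** ($n=k$).
>
> 1. Compute $\hat X_0$ by Algorithm 1. Compute $\hat X_1$ by Algorithm 2 on the data $y+\varsigma\mathbf e_1$.
> 2. Draw $M$ further Gaussian measurements $\mathcal B$, and a uniformly shifted grid in $\mathbb R^M$ of side $\eta_0=\varsigma/\sqrt M$. To a cube with side $\eta$ and center $z$, attach the data $(y+\eta\sqrt M\mathbf e_1,\,z)$ for the operator $(\mathcal A,\mathcal B)$.
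> 3. Run Algorithm 2 for every cube with $|z-\mathcal B\hat X_1|\le C_2M/\sqrt d$.
> 4. Keep a cube if its matrix $X$ satisfies $|X-\hat X_1|\le C_2\sqrt{M/d}$ and has residual at most $C_2\eta M/\sqrt d$. Split each kept cube into $2^M$ children, and continue its run to the data of each child.
> 5. Repeat step 4 until $\eta<2d^{-3}$, and return the matrices of the kept cubes.

### 1.6 Earlier work

Nuclear norm minimization recovers $X_*$ from $O(k)$ measurements [RFP10, CP11]. For square matrices of fixed rank, its threshold is about $3k$ [CRPW12, DGM13]. Recent guarantees for non-convex methods, such as [WCXY26], also require a multiple of $k$.

Romanov and Gavish [RG18] found in simulations that message passing with the optimal shrinker of [GD17] succeeds close to $k$. Algorithm 1 is a variant of their iteration, analyzed by the conditioning technique of [Bol14, BM11], and we claim no novelty for it. It does not give Theorem 1, because at $n=k$ its contraction factor tends to one as the error decreases.

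For phase retrieval, lattice reduction works with $d+1$ measurements [AHSS17, SZB21]. It relies on hidden signs, which have no counterpart here.

The penalty $\phi$ is the log-determinant heuristic of [FHB03]. The search in Algorithm 3 is modeled on the Multi-Scale Search of [MS24], run in dimension $O(\log d)$. The Kac–Rice formula has been applied to empirical risks in [AMS25, MoSa26], from which we borrow the device of treating the residual as an unknown. Those works compute exponential rates at speed $d$. We need them at speed $\mu$, with only polynomial prefactors, for $\mu$ as small as $C\log d$. This is made possible by Lemmas A.1 and A.2.

## 2. Preliminaries

Until the last part of Section 8 we assume $1\le s_r(X_*)<2$. Only Section 6 uses an upper bound on $s_1(X_*)$.

**Geometry.** Given $X\in\mathcal X$, choose orthonormal bases in which $X=\mathrm{diag}(\Gamma,0)$, with $\Gamma$ an invertible $r\times r$ block. In the symmetric case use the same basis on both sides. The normal space is the lower right block. Tangent vectors and a chart are given by
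$$\xi=\begin{pmatrix}\xi_0&\xi_2\\ \xi_1&0\end{pmatrix},\qquad \xi\mapsto X+\xi+\psi(\xi),\qquad \psi(\xi)=\xi_1(\Gamma+\xi_0)^{-1}\xi_2.\tag{2.1}$$
The second fundamental form is $\mathrm{II}(\xi,\xi)=2\xi_1\Gamma^{-1}\xi_2$. For a normal vector $Y$, define the symmetric operator $S_Y$ by $\langle\xi,S_Y\xi\rangle=\langle Y,\mathrm{II}(\xi,\xi)\rangle$.

Put $\chi=|\Gamma^{-1}|^2$. Factor the image of the chart as
$$\binom{I}{\xi_1(\Gamma+\xi_0)^{-1}}(\Gamma+\xi_0)\big(I,\ (\Gamma+\xi_0)^{-1}\xi_2\big)$$
and expand the logarithms of the determinants. When $\|\Gamma^{-1}\|\le2$, this gives
$$\begin{gathered}\langle\nabla\phi,\xi\rangle=\operatorname{tr}(\Gamma^{-1}\xi_0),\qquad |\nabla\phi|^2=\chi,\qquad \operatorname{tr}\nabla^2\phi=\chi d+O(1),\\ \nabla^2\phi(\xi,\xi)=|\xi_1\Gamma^{-1}|^2+|\Gamma^{-1}\xi_2|^2-\operatorname{tr}\big((\Gamma^{-1}\xi_0)^2\big).\end{gathered}\tag{2.2}$$

In singular bases, $S_Y$ vanishes on $\xi_0$. On the remaining coordinates it is the direct sum over $i\le r$ of the blocks $s_i^{-1}\left(\begin{smallmatrix}0&Y\\Y^\top&0\end{smallmatrix}\right)$ in the rectangular case, and of the blocks $s_i^{-1}Y$ in the symmetric case. Hence, in both cases,
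$$\begin{gathered}\|S_Y\|\le2\|Y\|,\qquad \operatorname{tr}S_Y^2=(2+O(1/d))\,\frac{\chi d_1d_2}{\dim\mathbb V}\,|Y|^2,\\ \|\mathrm{II}(\xi,\cdot)\|_{\rm HS}^2=d_2|\xi_1\Gamma^{-1}|^2+d_1|\Gamma^{-1}\xi_2|^2+O(|\xi|^2).\end{gathered}\tag{2.3}$$
The trace of $S_Y$ is $0$ in the rectangular case and $\operatorname{tr}\Gamma^{-1}\operatorname{tr}Y$ in the symmetric case.

From now on $\Gamma,\chi,\xi,\psi$ refer to the chart at $X_*$, so that $\chi\in[1/4,r]$. For $X$ in this chart write $\Delta=X-X_*=\xi+\psi$. Let $\Delta_T,\Delta_N$ be its tangent and normal parts *at $X$*.

There are bases adapted to $X$ within $O(|\Delta|)$ of those of $X_*$. In these bases $\Gamma^{-1}$ changes by $O(|\Delta|)$, and the blocks of $\Delta_T$ are those of $\xi$ up to $O(|\Delta|^2)$. Taylor expansion gives
$$\begin{gathered}\Delta_N=-\tfrac12\mathrm{II}(\Delta_T,\Delta_T)+O(|\Delta|^3),\\ \langle\nabla\phi(X),\Delta\rangle=\operatorname{tr}(\Gamma^{-1}\xi_0)+\nabla^2\phi(X_*)(\xi,\xi)+O(|\Delta|^3),\\ \log J\le\tfrac12\|D\psi\|_{\rm HS}^2=\tfrac12\|\mathrm{II}(\xi,\cdot)\|_{\rm HS}^2+O(d|\Delta|^3),\end{gathered}\tag{2.4}$$
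where $J(\xi)$ is the volume element of the chart.

**Good event.** Let $\mathcal E$ be the event that, for all $v\in\mathbb R^n$,
$$\|\mathcal A^*v\|\le C\sqrt d\,|v|,\qquad |\mathcal A^*v|^2=(1+O(d^{-1/2}))\dim\mathbb V\,|v|^2,\tag{2.5}$$
and, in the symmetric case, $|\operatorname{tr}\mathcal A^*v|\le Cd|v|$. For $n\le Cd$, a net argument and the standard bounds on Gaussian singular values give $\mathbb P(\mathcal E)\ge1-e^{-cd}$. On $\mathcal E$, duality gives $|\mathcal AZ|\le C\sqrt{d\operatorname{rank}Z}\,|Z|$ for all $Z$. Consequently, for the parameters we use, $H$ has derivatives of order one to three bounded by $Cd$ on $\{|\Delta|\le1/4\}$.

**Newton's method.** We use Kantorovich's theorem in the following form.

> **(N)** Let $H,H'$ obey these derivative bounds. Suppose $\nabla H(X)=0$ and $\nabla^2H(X)\succeq\vartheta$, and that the first two derivatives of $H'-H$ at $X$ are at most $\epsilon\le c\vartheta^2/d$. Then $H'$ has a critical point within $C\epsilon/\vartheta$ of $X$. Newton's method for $H'$ converges to it quadratically from every point within $c\vartheta/d$ of $X$.

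## 3. Counting critical points

In Sections 3–5 we take $n=k+j$ with $0\le j\le\sqrt d$. The center in (1.1) is $X^\circ=X_*$ and the data are $y'=\mathcal AX_*+e$. Unless stated otherwise, $e=\sigma g$, where $g$ is an independent standard Gaussian vector and $d^{-4}\le\sigma\le1$.

For $X\in\mathcal X$ with $|\Delta|\le1/4$, define
$$w=\mathcal A\Delta-e,\qquad \tau^2=\frac{|\Delta|^2+\sigma^2}{n},\qquad \rho=\frac{|w|}{\tau},\qquad \zeta=\frac{\rho^2}{n},\qquad \gamma=\lambda\nabla\phi+\Lambda\Delta_T,$$
$$a=\frac{\langle\zeta\Delta_T+\gamma,\Delta_T\rangle}{\rho\tau^2},\qquad b=\frac{|\Delta_N|^2+\sigma^2}{\tau^2},\qquad Q=\frac{|\zeta\Delta_T+\gamma|^2}{2\rho^2\tau^2}+\frac{a^2}{2b}.$$
Let $Y$ be the normal part of $\mathcal A^*w$. Then
$$\nabla H=\Pi_{T_X}\mathcal A^*w+\gamma,\qquad \nabla^2H=(\mathcal A|_{T_X})^*\mathcal A|_{T_X}+K,\qquad K=\lambda\nabla^2\phi+\Lambda(I+S_{\Delta_N})+S_Y.$$
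Let $\Sigma=I-\Delta_T\Delta_T^\top/(n\tau^2)$ on $T_X$. Its only eigenvalue different from $1$ is $b/n\ge d^{-C}$.

**Lemma 3.1.** *Fix $X$. The variable $\zeta$ is $\chi_n^2$-distributed. Given $w$, the density of $\nabla H(X)$ at $0$ is $(2\pi\rho^2\tau^2)^{-k/2}(n/b)^{1/2}e^{-Q}$. Given also $\nabla H(X)=0$,*
$$\nabla^2H=\Sigma^{1/2}W\Sigma^{1/2}+\frac{\gamma\gamma^\top}{|w|^2}+K,\qquad Y=\Big(\zeta+\frac{a\rho}{b}\Big)\Delta_N+\rho\tau Z'.\tag{3.1}$$
*Here $Z'$ is centered Gaussian with covariance at most $I$, and $W$ is an independent $k\times k$ Wishart matrix with $n-1$ degrees of freedom.*

*Proof.* Put $\bar{\mathcal A}=[\mathcal A,g]$ and $\bar\Delta=(\Delta,-\sigma)$. Then $w=\bar{\mathcal A}\bar\Delta$ and $|\bar\Delta|^2=n\tau^2$, which gives the law of $\zeta$.

Condition on $w$, and rotate $\mathbb R^n$ so that $w$ is a positive multiple of $\mathbf e_1$. The last $n-1$ rows of $\bar{\mathcal A}$ are independent standard Gaussian vectors of $\bar\Delta^\perp$. Their restrictions to $T_X$ have covariance $\Sigma$. The first row is $\bar{\mathcal A}^*w/|w|$, and $\bar{\mathcal A}^*w=\zeta\bar\Delta+\rho\tau Z$, with $Z$ another independent standard Gaussian vector of $\bar\Delta^\perp$.

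Thus $\nabla H\sim N(\zeta\Delta_T+\gamma,\rho^2\tau^2\Sigma)$. The density follows from $\Sigma^{-1}=I+\Delta_T\Delta_T^\top/(b\tau^2)$.

If $\nabla H=0$, the first row restricted to $T_X$ is $-\gamma/|w|$. Moreover, $Z\perp\bar\Delta$ forces $\langle\rho\tau Z,(\Delta_N,-\sigma)\rangle=a\rho\tau^2$. The component of $Z$ orthogonal to $T_X$ and to $(\Delta_N,-\sigma)$ is unaffected by the conditioning. ∎

Write $\mathbb P_{X,\rho}$ for this conditional law. Let $\mathcal E'$ be the event that the bounds defining $\mathcal E$ hold for the single vector $v=w$. It is independent of $W$.

**Lemma 3.2.** *Let $\mathcal P$ be a property of critical points with $|\Delta|\le1/4$. Let $\nu\in[2,d]$ and $F$ be functions of $(X,\rho)$. Suppose that, wherever $\mathcal P$ can hold, we have on $\mathcal E'$*
$$\|K\|\le\nu/2,\qquad \max_{\omega\in\mathbb C,\,|\omega|=\nu}\big\{\operatorname{Re}\omega+\log|\det(I+K/\omega)|\big\}\le F.$$
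*Then the expected number, on $\mathcal E$, of critical points with property $\mathcal P$ is at most*
$$d^C\max_{\tau_0}\int\frac{d\rho}{\rho}\ \mathbb E_{\xi\sim N(0,\tau_0^2I_k)}\Big[\mathbf 1\{1\le\tau/\tau_0\le1+n^{-2}\}\ e^{\Xi}\ \mathbb P_{X,\rho}(\mathcal P\cap\mathcal E')^{1/2}\Big],$$
*where*
$$\Xi=\log J-\frac{|\psi|^2+\sigma^2}{2\tau^2}-Q+j\log\frac\rho\nu+F.$$

*Proof.* Critical points with $w\ne0$ are the zeros of the field
$$(X,w)\mapsto\big(\mathcal A\Delta-e-w,\ \Pi_{T_X}\mathcal A^*w+\gamma\big).$$
This field is Gaussian and, by Lemma 3.1, nondegenerate. At a zero, its Jacobian determinant is $\pm\det\nabla^2H$. We apply the Kac–Rice formula [AW09, Chapter 6]: the expected number of zeros with a given property is the integral of the density of the field at $0$, times the conditional expectation of the absolute Jacobian on that property.

By Stirling's formula, the law of $\zeta$ is at most $d^Ce^{n/2}(\rho/n)^n\,d\rho/\rho$. So the expected number is at most
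$$d^C\int\frac{d\rho}\rho\int J\,d\xi\ \frac{e^{-n/2-Q}\rho^j}{(2\pi\tau^2)^{k/2}}\ \frac{\mathbb E_{X,\rho}\big[|\det\nabla^2H|\,;\,\mathcal P\cap\mathcal E'\big]}{(n-1)!}.$$

On $\mathcal E'$ we have $|\gamma|\le C\sqrt d|w|$. Hence $\tilde K=\Sigma^{-1/2}(K+\gamma\gamma^\top/|w|^2)\Sigma^{-1/2}$ has norm at most $d^C$, and it differs from $K$ by rank at most $3$. Also $|\det\nabla^2H|\le|\det(W+\tilde K)|$. By Lemmas A.1 and A.3, the $L^2$ norm of this determinant with respect to $W$ is at most $d^C(n-1)!\,\nu^{-j}e^F$.

Now apply Cauchy–Schwarz and write $n=(|\xi|^2+|\psi|^2+\sigma^2)/\tau^2$ in the exponent. Finally, split the range of $\tau$ into $d^C$ intervals of ratio $1+n^{-2}$. On each of them, $(2\pi\tau^2)^{-k/2}e^{-|\xi|^2/2\tau^2}$ is at most twice the density of $N(0,\tau_0^2I_k)$. ∎

## 4. Bounds on the Hessian

To the parameters $(\lambda,\Lambda,\sigma)$ we attach
$$L=\lambda\chi d+\Lambda n,\qquad N=\sigma^2\chi d_1d_2,\qquad \mu=j+\sqrt L.$$
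Given $c_1,\epsilon_*>0$, we call the parameters *admissible* if
$$\log d\le\mu\le\epsilon_*d,\qquad N\le\mu^2/2000,\qquad\text{and either }L=0\text{ or }L+N\ge c_1\mu^2.$$
To a point $X$ we attach
$$m=\chi d_1d_2\tau^2,\qquad q=\frac{\sigma^2}{\tau^2},\qquad \ell=\frac L\rho,\qquad \theta=\frac{\lambda\sqrt\chi}{\rho\tau}.$$
Note that $mq=N$. Since $d_1d_2\le d^2/4$, we also have $m\theta^2\le\ell^2/4$.

We say that $X$ is *in the window* if
$$\mu/4\le\rho\le4\mu,\qquad m\le\rho/3,\qquad \rho+\ell-4m\ge\rho/4,\qquad q+\theta^2\le4\rho.\tag{4.1}$$

**Proposition 4.1.** *For every $c_1>0$ there are $\epsilon_*,c,C>0$ such that the following holds for admissible parameters. On $\mathcal E$, outside an event of probability $d^Ce^{-c\mu}$, every critical point in the window satisfies*
$$|\rho+2m-j-\ell|\le\rho/100,\qquad |\rho+\ell-m-q-\theta^2|\le\rho/100,\tag{4.2}$$
*and $\nabla^2H\succeq c\mu^2/d$.*

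For orientation, take $d_1=d_2$ and $j=\Lambda=0$, and neglect the noise. The exact form of (4.2) then has the solution $\rho=4m$, $\ell=6m$, $\theta^2=9m$. The next lemma shows that, in general, (4.2) keeps a point away from the boundary of the window.

**Lemma 4.2.** *For admissible parameters, (4.1) and (4.2) imply*
$$\mu/2\le\rho\le2\mu,\qquad m\le0.3\rho,\qquad \rho+\ell-4m\ge\rho/2,\qquad q+\theta^2\le3\rho.$$
*They also imply $\ell+q-3m\ge c_2\rho$, where $c_2>0$ depends only on $c_1$.*

*Proof.* By homogeneity take $\rho=1$. Then $0.99\le j+\ell\le1.68$ and $\mu=j+\sqrt\ell$. Hence $0.99\le\mu\le2$ and $q+\theta^2\le3$.

If $q>1/10$, then $m=N/q\le1/50$, and all the claims follow.

If $q\le1/10$, then $\ell^2/4\ge m\theta^2\ge m(0.89+\ell-m)$. Equivalently, $(\ell-2m)^2\ge3.56m$. Since $\ell\ge0$ and $0<m\le1/3$, this forces
$$\ell\ge2m+1.88\sqrt m\ge5m.$$
Together with $\ell\le1.01+2m$, it gives $m\le0.3$. It also gives $1+\ell-4m\ge1$ and $\ell+q-3m\ge2\ell/5$.

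It remains to bound $\ell$ from below. As $\ell>0$, we have $L\neq0$, so $L+N\ge c_1\mu^2$. Here $L=\ell$ and $N=mq\le\ell/50$, whence $\ell\ge c_1/2$. ∎

*Proof of Proposition 4.1.* We fix a small $h>0$ depending on $c_2$, put $\delta_1=h^3$, and then choose $\epsilon_*$. The symbol $\varepsilon$ denotes quantities that tend to $0$, uniformly, as $d\to\infty$ and then $\epsilon_*\to0$. In the window,
$$j,\ \ell,\ m,\ q,\ \theta^2\le C\rho,\qquad \lambda,\Lambda\le C\rho^2/d,\qquad |\Delta|^2\le n\tau^2\le Cm/d\le C\epsilon_*.$$
We bound the number of offending critical points by Lemma 3.2.

**Step 1: the determinant.** On $\mathcal E'$ we have $\|Y\|\le C\sqrt d\rho\tau$ and $|Y|^2=(1+\varepsilon)\dim\mathbb V\,\rho^2\tau^2$. The latter holds because the tangent part of $\mathcal A^*w$ has rank at most $2r$. Also $|\operatorname{tr}S_Y|\le Cd\rho\tau\le C\rho^{3/2}$. So (2.2) and (2.3) give
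$$\|K\|\le\varepsilon\rho,\qquad \operatorname{tr}K=\rho\ell+\varepsilon\rho^2,\qquad \operatorname{tr}K^2=2m\rho^2+\varepsilon\rho^3.$$
For $\omega=\nu e^{it}$ with $|\nu/\rho-1|\le2h$, expanding the logarithm yields
$$\operatorname{Re}\omega+\log|\det(I+K/\omega)|=\Big(\nu+\frac{\rho\ell}\nu\Big)\cos t-\frac{m\rho^2}{\nu^2}\cos2t+\varepsilon\rho.\tag{4.3}$$
We have $1-\cos2t\le4(1-\cos t)$ and $\rho+\ell-4m\ge\rho/4$, so the main term is largest at $t=0$. Thus we may take $F+j\log(\rho/\nu)=f(\nu)+\varepsilon\rho$, where
$$f(\nu)=\nu+\frac{\rho\ell}{\nu}-\frac{m\rho^2}{\nu^2}-j\log\frac\nu\rho.$$
At $\nu=\rho$,
$$f(\rho)=\rho+\ell-m,\qquad \rho f'(\rho)=\rho+2m-j-\ell,\qquad \rho^2f''(\rho)=j+2\ell-6m.\tag{4.4}$$

**Step 2: the relations (4.2).** Call $\xi$ *regular* if
$$\|\xi_1^\top\xi_1-d_1\tau^2I\|,\quad \|\xi_2\xi_2^\top-d_2\tau^2I\|,\quad |\xi_0|^2\ \le\ \epsilon_*^{1/4}d\tau^2.$$
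Irregular $\xi$ have Gaussian measure at most $e^{-c\sqrt{\epsilon_*}d}$. Since $\Xi\le C\rho\le C\epsilon_*d$ throughout the window, they contribute at most $d^Ce^{-\mu}$.

Put $\beta=\operatorname{tr}(\Gamma^{-1}\xi_0)/(\tau_0\sqrt\chi)$, a standard Gaussian variable. For regular $\xi$, equations (2.2)–(2.4) give
$$\begin{gathered}\log J\le m+\varepsilon\rho,\qquad |\psi|^2,\ |\Delta_N|^2=(1+\varepsilon)m\tau^2,\qquad |\Delta_T|^2=(1+\varepsilon)n\tau^2,\\ b=m+q+\varepsilon\rho,\qquad a=\rho+\ell+\theta\beta+\varepsilon\rho,\qquad \frac{|\zeta\Delta_T+\gamma|^2}{\rho^2\tau^2}=\theta^2+\varepsilon\rho.\end{gathered}\tag{4.5}$$
In the formula for $a$, the term $\zeta\Delta_T$ contributes $\rho$, the term $\Lambda\Delta_T$ contributes $\Lambda n/\rho$, and the term $\lambda\nabla\phi$ contributes $\theta\beta+\lambda\chi d/\rho$. The last formula uses $(\zeta+\Lambda)|\Delta_T|/(\rho\tau)\le C\rho/\sqrt d$.

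Substitute (4.4) and (4.5) into $\Xi$, using $a^2/2b=(a-b)^2/2b+a-b/2$. The terms in $m,q,\ell,\rho$ cancel, leaving
$$\Xi\le-\theta\beta-\frac{\theta^2}2-\frac{(a-b)^2}{2b}+f(\nu)-f(\rho)+\varepsilon\rho.\tag{4.6}$$
For given $\tau_0$ and $\rho$, the number $\theta$ is constant up to a negligible error. The factor $e^{-\theta\beta-\theta^2/2}$ therefore turns the law of $\beta$ into $N(-\theta,1)$.

It follows that critical points violating one of
$$|\beta+\theta|\le\delta_1\sqrt\rho,\qquad (a-b)^2\le\delta_1^2\rho b,\qquad |f'(\rho)|\le\delta_1\tag{4.7}$$
contribute at most $d^Ce^{-c\delta_1^2\mu}$. For the first two conditions take $\nu=\rho$. For the third take $\nu=(1\pm c\delta_1)\rho$, with the sign that decreases $f$. By (4.4) and (4.5), conditions (4.7) imply (4.2), with errors at most $C\delta_1\rho$.

Now fix a regular $\xi$ and a $\rho$ satisfying (4.7), and put $\vartheta=\delta_1\rho^2/n$. In view of (4.6) with $\nu=\rho$, it remains to prove
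$$\mathbb P_{X,\rho}\big(\nabla^2H\not\succ\vartheta,\ \mathcal E'\big)\le d^Ce^{-c\delta_1^2\rho}.\tag{4.8}$$

**Step 3: the direction of the error.** The conditioning makes $\Sigma$ small in the direction $u=\Delta_T/|\Delta_T|$, which needs separate treatment. By (2.2)–(2.4) and regularity,
$$\lambda\nabla^2\phi(u,u)+\Lambda=\frac{\rho\ell+\varepsilon\rho^2}{n},\qquad \langle u,S_{\Delta_N}u\rangle=-(1+\varepsilon)\frac{2m}n,\qquad \mathbb E|S_{Z'}u|^2\le(1+\varepsilon)\frac{2m}{n\tau^2}.$$

The variable $\langle u,S_{Z'}u\rangle$ is centered Gaussian with bounded variance, and $\rho/(n\tau)\ge c\sqrt\rho$. The function $Z'\mapsto|S_{Z'}u|$ is $C$-Lipschitz, and $m/(n\tau^2)\asymp d$. So, outside probability $Ce^{-c\delta_1^2\rho}$,
$$\rho\tau\,|\langle u,S_{Z'}u\rangle|\le\delta_1\rho^2/n,\qquad |S_{Z'}u|^2\le(1+\delta_1)\frac{2m}{n\tau^2}.$$

By (4.7) and $m\le2b\le C\rho$, we have $|a|m/b\le m+C\delta_1\rho$ and $|a|\sqrt m/b\le C\sqrt\rho$. The second bound shows that the term of (3.1) proportional to $\Delta_N$ contributes at most $C\tau\rho^{3/2}=\varepsilon\rho^{3/2}/\sqrt n$ to $\|K\|$. Altogether,
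$$\langle u,Ku\rangle\ge\frac\rho n(\ell-2m-C\delta_1\rho),\qquad |Ku|^2\le\frac{\rho^2}n(2m+C\delta_1\rho).$$

Put $\nu_1=(1-2h)\rho$ and $\nu_2=(1-h)\rho$. On $u^\perp$, the operator $\nu_1\Sigma+K-\vartheta$ is at least $(1-3h)\rho$. Its Schur complement in the direction $u$ is therefore at least
$$\frac{\nu_1b}{n}+\langle u,Ku\rangle-\vartheta-\frac{|Ku|^2}{(1-3h)\rho}\ \ge\ \frac\rho n\,(\ell+q-3m-Ch\rho)\ \ge\ \frac{c_2\rho^2}{2n},$$
by Lemma 4.2 and the choice of $h$. Consequently the matrix
$$\tilde K=\Sigma^{-1/2}\big(K-\vartheta+\gamma\gamma^\top/|w|^2\big)\Sigma^{-1/2}$$
satisfies $\nu_1+\tilde K\succeq d^{-C}$.

**Step 4: positivity.** The event $\nabla^2H\succ\vartheta$ is the event $W+\tilde K\succ0$. Apply Lemma A.2 to $W$ and $\tilde K$, with the above $\nu_1,\nu_2$ and with $n-1$ degrees of freedom.

The matrix $\tilde K$ differs from $K-\vartheta$ by rank at most $3$, and the shift by $\vartheta$ changes (4.3) by at most $C\delta_1\rho$. By Lemma A.3, the quantity $A$ of Lemma A.2 satisfies
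$$A\ge d^{-C}\rho^{-j}\exp\Big(\min_{[\nu_1,\nu_2]}f-C\delta_1\rho\Big).$$
Next apply Lemma A.1 with $\nu=\rho$, and then Lemma A.3. Since $R=(n-1)/\nu_2-1$ exceeds $k/(\rho-\|K-\vartheta\|)$ by at least $1$, the integral defining $B$ converges, and
$$B\le d^C\rho^{-j}\exp\big(f(\rho)+C\delta_1\rho\big).$$

By (4.4), (4.7) and (4.1),
$$\rho^2f''(\rho)\ge\rho+\ell-4m-\delta_1\rho\ge\rho/5.$$
Hence $f(\nu)-f(\rho)\ge h^2\rho/10-Ch^3\rho$ on $[\nu_1,\nu_2]$. For small $h$ we get $B/A\le d^Ce^{-h^2\rho/20}$. This proves (4.8). ∎

## 5. Small residuals are rare

**Proposition 5.1.** *Fix $C',C_1\ge1$, and let $M=\lceil C_1\log d\rceil$ and $n=k+M$. Let $\eta\ge d^{-3}$, and let $e$ be deterministic with $\eta\sqrt M\le|e|\le C'M/\sqrt d$. Put $R_0=C'\sqrt{M/d}$ and $w_0=C'\eta M/\sqrt d$. Then*
$$\mathbb P\big(\mathcal E,\ \exists X\in\mathcal X:\ |\Delta|\le R_0,\ |\mathcal A\Delta-e|\le w_0\big)\le\big(C\eta\sqrt M/|e|\big)^M.$$

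*Proof.* The probability depends on $e$ only through $|e|$. Put $\sigma=|e|/\sqrt n$. With probability at least $d^{-C}$, the norm $|\sigma g|$ is within $w_0$ of $|e|$. Since $d^C\le C^M$ after adjusting $C$, it suffices to treat the noise $\sigma g$, with $2w_0$ in place of $w_0$.

Take $\lambda=0$ and $\Lambda=w_0^2/R_0^2\le CM^2/d$. If such an $X$ exists, then the minimizer of $H$ over $\{|\Delta|\le1/4\}$ is a critical point with $|\Delta|\le3R_0$ and $|w|\le3w_0$. It has $w\ne0$, since otherwise $\Delta_T=0$, hence $\Delta=0$ and $g=0$.

We count such critical points by Lemma 3.2 with $\nu=M$. On $\mathcal E'$,
$$\|K\|\le CM^{3/2}/\sqrt d,\qquad |\operatorname{tr}K|\le CM^2,\qquad \operatorname{tr}K^2\le CM^3.$$
So we may take $F=CM$. Also $\log J\le CdR_0^2\le CM$ and $Q\ge0$. The expected count is therefore at most
$$C^M\sup_{\tau>0}e^{-\sigma^2/2\tau^2}\int_0^{4w_0/\tau}\Big(\frac\rho M\Big)^M\frac{d\rho}\rho\ \le\ \Big(\frac{Cw_0}{\sigma\sqrt M}\Big)^M.$$
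This is the claimed bound. ∎

## 6. Analysis of the warm start: proof of Theorem 2

All $o(\cdot)$ terms below are uniform in $t\le d^{1/8}$ and hold w.h.p. The operator $\mathcal A$ has $(1+o(1))rd$ rows. Put $R_t=\Pi_{E_t^\perp}X_*$, $u_t=|R_t|^2$ and $u_{-1}=\infty$. We show by induction that $u_{t+1}\le(1-c)u_t$ until the algorithm stops, with $c=c(\delta)>0$.

Block $t$ is independent of $E_t$. Standard bounds for Gaussian linear regression give
$$\hat u_t=(1+o(1))u_t,\qquad |P_t-\Pi_{E_t}X_*|\le Cd^{-3/16}\sqrt{u_t}.$$
Elements of $E_t$ have rank at most $rt$. Hence, on $\mathcal E$,
$$|y-\mathcal AP_t-\mathcal AR_t|=o(\sqrt{du_t}).\tag{6.1}$$

Reveal $\mathcal AX_*$ and the blocks first. Then reveal $\mathcal A^*v_0$, $\mathcal A|_{E_1}$, $\mathcal A^*v_1,\dots$ in turn. Each query is determined by earlier answers, so the unrevealed part of $\mathcal A$ remains standard Gaussian. We use this twice.

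First, write $R_t=(u_t/u_{t-1})R_{t-1}+R'$. The vector $R'$ is orthogonal to $E_{t-1}+\mathbb RX_*$, and $|R'|^2=u_t(1-u_t/u_{t-1})$. So the component of $\mathcal AR'$ orthogonal to $v_0,\dots,v_{t-1}$ is a fresh Gaussian vector. By (6.1), the corresponding component of $\mathcal AR_{t-1}$ is $o(\sqrt{du_{t-1}})$. Using the induction hypothesis, we obtain
$$\alpha_t^2=(1+o(1))\,rd\Big(\frac1{u_t}-\frac1{u_{t-1}}\Big),\qquad\text{hence}\qquad rd\,\tau_t^2=(1+o(1))u_t.$$
For $t=0$ the same formulas follow directly from $v_0=\mathcal AX_*$.

Second, the component of $\mathcal A^*v_t/|v_t|$ orthogonal to $E_t+\mathbb RX_*$ is fresh. Complete it, with auxiliary randomness, to a standard Gaussian vector $Z_t$ of $\mathbb V$. The $Z_t$ are independent, and the completion has norm $o(\sqrt d)$. By (6.1), the component of $\mathcal A^*v_t/|v_t|$ along $R_t$ is $(1+o(1))\alpha_tR_t$. Thus $Y_t=X_*+Z_t/\alpha_t+o(\sqrt{u_t})$. Since the $u_i$ decrease geometrically,
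$$\bar Y_t=X_*+\tau_t\sum_{i\le t}(\tau_t\alpha_i)Z_i+o(\sqrt{u_t}).$$

The coefficients $(\tau_t\alpha_i)_{i\le t}$ form a unit vector. Take a union bound in Lemma A.4 over a $1/d$-net of such vectors, which has size $e^{o(d)}$, and over the polynomially many possible values of $s$. Before the algorithm stops, $s_r(X_*)/s\le C/\delta$. So the lemma applies, and it gives
$$u_{t+1}\le|s\,\mathrm{Sh}(\bar Y_t/s)-X_*|^2\le s^2(r-\epsilon)\le(1-c)u_t.$$

As $\log u_0\le Cd^{1/10}$, the algorithm stops before the blocks run out. At that time $|P_t-X_*|\le\delta/3$, so the truncation is within $\delta$ of $X_*$. Singular value decompositions are needed only up to a backward error $o(\sqrt{u_t})$, which Jacobi's method provides in polynomial time. ∎

## 7. Analysis of the homotopy: proof of Theorem 3

Put $\sigma=|e|/\sqrt n$, so that $N\asymp d|e|^2$. We choose the constants in the following order.

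- Choose $c_0$ so that $N\le M^2/2000$ whenever $|e|\le2\varsigma$.
- Choose $c_1$ so that $L+N\ge c_1\mu^2$ whenever $|e|\ge\varsigma$ and $j\le M$.
- Take $\epsilon_*$ from Proposition 4.1, and let $\epsilon_0$ be small enough that $\mu\le\epsilon_*d$ along the path.

Then the whole path of Algorithm 2 is admissible, and $\mu\ge M$ on it. We first analyze the path with the center $X^\circ=X_*$.

**Discretization.** Let $(\lambda_i,\Lambda_i,e_i)$ be the grid points of the path, and put $\sigma_i=|e_i|/\sqrt n$. For a fixed noise vector, the probability that the conclusion of Proposition 4.1 fails depends only on the norm of that vector. Moreover, $|g|/\sqrt n\in[1,1+d^{-C_3}]$ with probability at least $d^{-C}$. By averaging, there is a deterministic $t_i\in[1,1+d^{-C_3}]$ such that, for the noise $t_ie_i$, the conclusion fails on $\mathcal E$ with probability at most $d^Ce^{-cM}$.

Let $H_i$ be the corresponding energy. We fix $C_3$ large and then $C_1$ large. W.h.p. the conclusion of Proposition 4.1 then holds for all $i$.

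**The first point.** Here $\lambda=0$ and $\Lambda=\epsilon_0^2n$. Without noise, $X_*$ is a critical point with Hessian at least $\Lambda$. By (N), $H_0$ has a critical point with $|\Delta|\le CM/d$. Writing $G=\mathcal A|_{T_{X_*}}$, it satisfies
$$\Delta=(G^*G+\Lambda)^{-1}G^*e+O(|\Delta|^2),\qquad w=-\Lambda(GG^*+\Lambda)^{-1}e+O(\sqrt d|\Delta|^2).$$
The spectral measure of $GG^*/n$ at the fixed vector $e$ converges to the Marchenko–Pastur law. Its density near $0$ is asymptotic to $1/(\pi\sqrt x)$. Hence, up to factors that tend to $1$ as $d\to\infty$ and then $\epsilon_0\to0$,
$$|\Delta|^2\sim\frac{\sigma^2}{2\epsilon_0},\qquad |w|^2\sim\frac{\epsilon_0n\sigma^2}{2}.$$
So $\rho\sim\epsilon_0n\sim\mu$ and $q\sim2\rho$, while $\theta=0$ and $m=N/q=o(1)$. For small $\epsilon_0$, this point is in the window.

**Continuation.** Suppose $H_i$ has a critical point $X_i$ in the window. By Proposition 4.1 its Hessian is at least $c\mu^2/d\ge1/d$, and it satisfies the stronger inequalities of Lemma 4.2. By (N), $H_{i+1}$ has a critical point $X_{i+1}$ within $d^{-C_3+C}$ of $X_i$. Since $\tau$ and $|w|$ are at least $d^{-5}$, the quantities in (4.1) change by $o(\rho)$. So $X_{i+1}$ is in the window. By induction, $X_i$ exists and satisfies the conclusions of Proposition 4.1 for all $i$.

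**The algorithm follows $X_i$.** The algorithm's energy differs from $H_i$ in two ways. It uses $e_i$ in place of $t_ie_i$, which changes the first two derivatives by at most $d^{-C_3+C}$. It also uses the center $\hat X_0$, which changes them by at most $C\Lambda\delta$.

The second change is present only during step 1 of Algorithm 2. There $\mu\ge c\epsilon_0d$, so the Hessians are at least $c\epsilon_0^2d$. If $\delta$ is a small enough constant, (N) shows inductively that the iterate stays within the region of quadratic convergence around $X_i$. Once $\Lambda=0$, it is within $d^{-C_3+C}$ of $X_i$.

**The output.** If $n=k$, the final value of $\mu$ is at most $CM$. Hence $|\Delta|^2\le Cm/d\le CM/d$, which is part 1.

If $n=k+M$ and $L=0$, then $\mu=M$ and $\ell=\theta=0$. So (4.2) gives $q\ge\rho/2$, that is, $\tau^2\le2\sigma^2/\rho$. Since $M/2\le\rho\le2M$,
$$|\Delta|^2\le n\tau^2\le4|e|^2/M,\qquad |w|=\rho\tau\le2|e|\sqrt{M/n}.$$
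This is part 2. ∎

## 8. Multi-scale search: proof of Theorem 1

**Part I: the planted solution survives.** By Theorem 2 and part 1 of Theorem 3, w.h.p. $|\hat X_0-X_*|\le\delta$ and $|\hat X_1-X_*|\le C\sqrt{M/d}$. Put $z_*=\mathcal BX_*$. Since $\mathcal B$ is independent of $\hat X_1$, w.h.p. $|\mathcal B\hat X_1-z_*|\le CM/\sqrt d$.

The position of $z_*$ within its cube of side $\eta_0$ is uniform and independent of $(\mathcal A,\mathcal B)$. Condition on this position, and label all cubes relative to $z_*$. The noise vector attached to each cube,
$$e=(\eta\sqrt M\mathbf e_1,\ z-z_*),$$
is then deterministic.

The cubes containing $z_*$ have $\eta\sqrt M\le|e|\le2\eta\sqrt M$, and their noise vectors form a path as in part 2 of Theorem 3. If $C_2$ is large, the first of these cubes is examined and all of them are kept. The last one carries a matrix within $Cd^{-3}$ of $X_*$.

W.h.p. the square Gaussian matrix $\mathcal A|_{T_{X_*}}$ has smallest singular value at least $2/d$. For $|\Delta|\le d^{-2}$, it follows on $\mathcal E$ that $\mathcal A|_{T_X}$ has smallest singular value at least $1/d$. The Newton increment at $X$ is
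$$-\Delta_T-(\mathcal A|_{T_X})^{-1}\mathcal A\Delta_N.$$
So the new error is at most $Cd^{3/2}|\Delta|^2$. Hence every point of $\mathcal X$ within $d^{-2}$ of $X_*$ is an approximate solution with limit $X_*$.

**Part II: complexity.** For $R\ge1$, a grid of side $\eta$ has at most $(CR)^M$ centers within $R\eta\sqrt M$ of a given point. So step 3 examines at most $C^M$ cubes. On the events of Part I, every cube ever examined has $|e|\le CM/\sqrt d$, and the matrix of a kept cube has $|\Delta|\le C\sqrt{M/d}$.

By Proposition 5.1, a cube with $|e|\ge R\eta\sqrt M$ is kept with probability at most $(C/R)^M$ on these events. Sum over the $O(\log d)$ dyadic values of $R$ and over the $O(\log d)$ generations. The expected number of kept cubes is at most $C^M\log^2d\le d^C$. Each has $2^M$ children. By Markov's inequality, the running time is w.h.p. polynomial.

**Part III: conclusion.** To remove the normalization $1\le s_r(X_*)<2$, run Algorithm 3 on $2^iy$ for every integer $|i|\le2d^{1/10}$. Stop any run that exceeds the polynomial time bound or meets an undefined operation. Return the union of the rescaled lists. One value of $i$ gives the correct normalization, which proves part 1.

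For part 2, compute this list from the first $k$ equations, and apply $d$ Newton steps to each element. One element is then within $e^{-3d}$ of $X_*$. Return an element that minimizes $|\langle A_{k+1},X\rangle-y_{k+1}|$. W.h.p. the minimum is less than $e^{-2d}$.

The list is independent of $A_{k+1}$. An element at distance more than $e^{-d}$ from $X_*$ therefore achieves a value below $e^{-2d}$ with probability at most $e^{-d}$. A union bound over the list shows that w.h.p. the output is within $e^{-d}\le d^{-2}s_r(X_*)$ of $X_*$. By Part I, it is an approximate solution with limit $X_*$. ∎

## Appendix A. Tools: random matrix theory

In Lemmas A.1 and A.2, $W=G^\top G$, where $G$ is an $n\times k$ standard Gaussian matrix, and $K$ is a deterministic symmetric $k\times k$ matrix.

**Lemma A.1.** *For every $\nu>0$,*
$$\big(\mathbb E\det(W+K)^2\big)^{1/2}\le(n+1)!\ \nu^{-n}\max_{|\omega|=\nu}\big|e^\omega\det(\omega+K)\big|.$$

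*Proof.* By rotational invariance take $K=\mathrm{diag}(\kappa_i)$. Then $\det(W+K)=\sum_S\det W_S\prod_{i\notin S}\kappa_i$, where $W_S$ runs over the principal submatrices. Only sets with $|S|\le n$ contribute.

We compute the mixed moments of these minors, as in [DMO08]. Let $p=|S\cap T|$. Given the columns of $G$ indexed by $S\cap T$, the two minors are independent. By Gram–Schmidt, the first has conditional mean $\det W_{S\cap T}\,(n-p)!/(n-|S|)!$, and similarly for the second. Also $\mathbb E\det W_{S\cap T}^2=\prod_{i<p}(n-i)(n-i+2)$. Hence
$$\mathbb E\det W_S\det W_T=\frac{n!\,(n+2)!}{(n-|S|)!\,(n-|T|)!}\int_0^1(1-z)z^{n-p}\,dz.$$

For fixed $z\in(0,1)$, the average of $e^{\sqrt z\nu_1}(\sqrt z\nu_1)^{|S|-n}$ over the circle $|\nu_1|=\nu$ is $1/(n-|S|)!$, or $0$ if $|S|>n$. Use this for $S$, and likewise for $T$ with a variable $\nu_2$. Summing over $S$ and $T$ gives
$$\mathbb E\det(W+K)^2=n!\,(n+2)!\int_0^1(1-z)\operatorname*{Av}_{\nu_1,\nu_2}\Big[\frac{e^{\sqrt z(\nu_1+\nu_2)}}{(\nu_1\nu_2)^n}\prod_i\big(\kappa_i^2+\sqrt z(\nu_1+\nu_2)\kappa_i+\nu_1\nu_2\big)\Big]dz.$$

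Write $\nu_{1,2}=\nu e^{i(\varphi\pm t)}$. Choose $t'$ with $\cos t'=\sqrt z\cos t$, and put $\omega_{1,2}=\nu e^{i(\varphi\pm t')}$. Then $\omega_1+\omega_2=\sqrt z(\nu_1+\nu_2)$ and $\omega_1\omega_2=\nu_1\nu_2$. The bracket therefore equals $\prod_{l=1,2}\omega_l^{-n}e^{\omega_l}\det(\omega_l+K)$, and the bound follows. ∎

**Lemma A.2.** *Let $h\in(0,1)$ and $\nu_1\ge1$, and let $(1+h)\nu_1\le\nu_2\le n/2$. Suppose $\nu_1+K\succ0$. Put $R=n/\nu_2-1$ and*
$$A=\min_{\nu_1\le\nu\le\nu_2}e^\nu\nu^{-n}\det(\nu+K),\qquad B=\frac1{n!}\int_0^\infty e^{-tR}\,\mathbb E|\det(W+K+t)|\,dt.$$
*Then $\mathbb P(W+K\not\succ0)\le C_hn^4(B/A)^{1/3}$.*

*Proof.* Put $D=W+K$ and $R'=n/\nu_1-1\ge(1+h)R$. Define
$$U=(2\pi)^{-k/2}\int_{R\le|v|^2\le R'}e^{-v^\top Dv/2}\,dv,\qquad V=\int_0^\infty e^{-tR}|\det(D+t)|\,dt.$$

We have $\mathbb Ee^{-v^\top Wv/2}=(1+|v|^2)^{-n/2}$. Split the domain of $U$ into at most $n^3$ shells on which $|v|^2$ varies by at most $n^{-2}$. On the shell starting at $|v|^2=n/\nu-1$,
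$$(1+|v|^2)^{-n/2}\le2(e\nu/n)^{n/2}e^{-\nu/2}e^{-\nu|v|^2/2}.$$
Gaussian integration and Stirling's formula give $\mathbb EU\le Cn^4(n!A)^{-1/2}$.

Now suppose $\lambda_{\min}(D)\le0$. Choose $t>-\lambda_{\min}(D)\ge0$ with $\operatorname{tr}(D+t)^{-1}=(R+R')/2$. For $v\sim N(0,(D+t)^{-1})$, the variable $|v|^2$ is a weighted sum of $\chi_1^2$ variables, with mean at the midpoint of $[R,R']$.

It lies in $[R,R']$ with probability at least $c_h$. Indeed, only boundedly many weights exceed a small multiple of the mean. Require the corresponding $\chi_1^2$ variables to be close to $1$, and apply Chebyshev's inequality to the rest. Since $t>0$, we conclude that $U\ge c_he^{tR/2}\det(D+t)^{-1/2}$.

The function $t'\mapsto\det(D+t')$ is increasing for $t'\ge t$, so $V\ge e^{-tR}\det(D+t)/R$. Thus $U^2V\ge c_h^2/n$ whenever $D\not\succ0$. The lemma follows from Markov's inequality and $\mathbb E(U^2V)^{1/3}\le(\mathbb EU)^{2/3}(\mathbb EV)^{1/3}$. ∎

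**Lemma A.3.** *Let $K,\tilde K$ be symmetric, with $\operatorname{rank}(\tilde K-K)\le3$ and $\|\tilde K\|\le d^C$. Let $2\le\nu\le d$ and $\|K\|\le\nu/2$. For $|\omega|=\nu$ and $t\ge0$,*
$$|\det(\omega+t+\tilde K)|\le(d^{C'}+t)^3\,e^{tk/(\nu-\|K\|)}\,|\det(\omega+K)|.$$
*If $\nu+\tilde K\succeq d^{-C}$, then $\det(\nu+\tilde K)\ge d^{-C'}\det(\nu+K)$.*

*Proof.* Let $\kappa_i$ be the eigenvalues of $K$. A perturbation of rank $3$ shifts the ordered singular values by at most three places. Those of $\omega+t+K$ are at most $|\omega+\kappa_i|+t$, and $|\omega+\kappa_i|\ge\nu-\|K\|\ge1$. This gives the first bound. The second follows in the same way from the interlacing of eigenvalues. ∎

For the last lemma put $p=d_1d_2/d^2\le1/4$. Define $\mathrm{sh}(s)=s^{-1}\sqrt{(s^2-1)^2-4p}$ for $s^2>1+2\sqrt p$, and $\mathrm{sh}(s)=0$ otherwise. This is the nondecreasing shrinker of [GD17]. Let $\mathrm{Sh}(Y)$ be obtained by applying $\mathrm{sh}$ to the top $r$ singular values of $Y$ and setting the others to zero.

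We use the following theorem [BGN11, BGN12]. Let $Z$ be standard Gaussian in $\mathbb V$. Suppose $p$ converges, and $X\in\mathcal X$ has singular values converging to finite limits $\sigma_1,\dots,\sigma_r$. Then $s_i(X+Z/\sqrt d)\to s(\sigma_i)$ in probability for $i\le r$, where
$$s(\sigma)^2=\sigma^2+1+p/\sigma^2\ \text{ if }\sigma^4>p,\qquad s(\sigma)^2=1+2\sqrt p\ \text{ otherwise}.$$

**Lemma A.4.** *For every $C'$ there is $\epsilon>0$ such that the following holds for large $d$. If $X\in\mathcal X$ and $s_r(X)\le C'$, then with probability at least $1-e^{-\epsilon^2d/2}$,*
$$|\mathrm{Sh}(X+Z/\sqrt d+E)-X|^2\le r-\epsilon\qquad\text{for all }E\in\mathbb V\text{ with }\|E\|\le\epsilon.$$

*Proof.* By Gaussian isoperimetry, it suffices to obtain probability $1/2$ with the bound $\|E\|\le2\epsilon$. Suppose this fails along a sequence with $d\to\infty$ and $\epsilon\to0$. Pass to a subsequence along which $p$ converges and $s_i(X)\to\sigma_i\in[0,\infty]$. Put $Y=X+Z/\sqrt d+E$.

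Assume first that all $\sigma_i$ are finite. The function $\Phi(Y)=\sum_{i\le r}\int_0^{s_i(Y)}\mathrm{sh}$ is convex, and $\mathrm{Sh}(Y)$ is a subgradient. Hence, for $t>0$,
$$\langle\mathrm{Sh}(Y),X\rangle\ge\frac{\Phi(Y)-\Phi(Y-tX)}{t}.$$
Let $d\to\infty$ and then $t\to0$, and use the identity $\sigma s'(\sigma)=\mathrm{sh}(s(\sigma))$. This gives $\langle\mathrm{Sh}(Y),X\rangle\ge\sum_i\mathrm{sh}(s(\sigma_i))^2-o(1)$. The loss is therefore at most
$$\sum_i\big[\sigma_i^2-\mathrm{sh}(s(\sigma_i))^2\big]+o(1).$$

Put $x=\sigma_i^2$. If $x^2\le p$, the $i$-th term is $x\le1/2$. Otherwise, with $x'=p/x\le1/2$, it equals
$$1-\frac{1+x'+x'^2-3p}{1+x+x'}.$$
In both cases it is at most $1-1/(8+8\sigma_i^2)$.

In general, write $X=X_1+X_2$, where $X_1$ carries the $r'<r$ diverging singular values. Let $T_1$ be the tangent space at $X_1$ to the matrices of rank $r'$. Put $D=Y-X_1$, which has bounded operator norm. Write $Y=Y_1+Y_2$, where $Y_1$ is the rank $r'$ truncation.

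Let $\hat P,\hat P'$ project onto the orthogonal complements of the left and right singular spaces of $Y_1$. These singular spaces are within $o(1)$ of those of $X_1$, and $\|\hat PX_1\|\le2\|D\|$. So $\hat PX_1\hat P'=o(1)$. Consequently, in operator norm,
$$Y_2=\hat PY\hat P'=\Pi_{T_1^\perp}D+o(1),\qquad Y_1=X_1+\Pi_{T_1}D+o(1).$$

Since $\mathrm{sh}(s)=s+O(1/s)$, the diverging part contributes $|\Pi_{T_1}Z|^2/d+o(1)=r'+o(1)$ to the loss. This error is asymptotically orthogonal to the remaining one, to which the first case applies with rank $r-r'$. The total loss is at most $r-1/(8+8C'^2)+o(1)$, a contradiction. ∎
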